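\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ex}[defn]{Example}
\newtheorem*{rmq}{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{lemme}[defn]{Lemma}
\newtheorem*{introthm}{Theorem}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Ex}{ex}
\DeclareMathOperator{\Tr}{Tr}

\title{Dense families of hypergraphs of girth five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The girth of a hypergraph is the length of its shortest Berge cycle. For every $r\geq 3$, we construct $r$-uniform hypergraphs of girth at least five with $N$ vertices and $N^{3/2-o(1)}$ edges. This exponent is optimal, and to our knowledge it had only been reached for $r\leq 6$. The construction also yields $k$-fold Sidon sets of size $N^{1/2-o(1)}$ for every $k$, and hypergraphs of girth at least six with $N^{23/17-o(1)}$ edges in every uniformity.
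\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Ex_r(N,g)$ be the largest number of edges in an $r$-uniform hypergraph with $N$ vertices and girth at least $g$. A count of paths gives $\Ex_r(N,5)=O(N^{3/2})$, and the search for matching constructions has advanced in two main steps. Lazebnik and Verstra\"ete \cite{LV} showed that $\Ex_3(N,5)=(\frac16+o(1))N^{3/2}$, and raised the problem for larger $r$. Haymaker, Tait and Timmons \cite{HTT} then proved that $\Ex_r(N,5)=N^{3/2-o(1)}$ for $r=4,5,6$. It had been stated in \cite{TV} that a technique of Ruzsa \cite{Ruzsa} gives this estimate for every $r$, but an obstacle to that argument is pointed out in \cite{HTT}, and the case $r\geq 7$ was left open. For arbitrary $r$, the authors of \cite{HTT} turn to linear codes. With the codes of Dumer \cite{Dumer}, this leads to the exponent $10/7$ for girth five and $4/3$ for girth six.

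The problem has a counterpart in additive number theory. A set is called $k$-fold Sidon if it contains only trivial solutions to the translation invariant equations in at most four variables with coefficients bounded by $k$. It is conjectured in \cite{LV} that there are such sets in $\Z/N\Z$ of size at least $c_k\sqrt N$ for infinitely many $N$. Ruzsa's technique combines a parabola modulo a prime with the sets of Behrend \cite{Behrend}, and it reaches the size $N^{1/2-o(1)}$ for equations of the form $a(x-y)=b(z-w)$. The difficulty is to treat all the equations at the same time.

Our hypergraphs resemble the symmetric triangle presentations of Lou\'e \cite{Loue}. There, a group $G$ acts regularly, the triangles are generated from a subset $S\subseteq G$ by a multiplier, and the triangles coming from different parts of $S$ can be altered independently. Lou\'e uses this freedom to reverse some orbits of triangles. We use $r$ multipliers, and discard orbits of edges. Hypergraphs of this form already appear in \cite{LV,TV,HTT}, and our contribution is the choice of the orbits to keep. We select a prime modulo which every short cycle has a shape defined over a real number field, and we eliminate all those shapes with Behrend's sphere argument, carried out in the ring of integers of that field. The main result is the following.

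\begin{introthm}
For every $r\geq 3$ there is $c>0$ such that, for all large $N$,
\[ N^{3/2}e^{-c\sqrt{\log N}}\leq \Ex_r(N,5)\leq \frac{N^{3/2}}{r(r-1)}+\frac Nr . \]
Moreover, for every $k\geq 1$ there is $c'>0$ such that, for all large $N$, both $\set{1,\dots,N}$ and $\Z/N\Z$ contain a $k$-fold Sidon set of size at least $N^{1/2}e^{-c'\sqrt{\log N}}$.
\end{introthm}

This determines the exponent in both problems. It does not decide whether the factor $N^{o(1)}$ can be removed.

Less is known for girth six, even when $r=3$. Conlon, Fox, Sudakov and Zhao \cite{CFSZ} proved that $\Ex_r(N,6)=o(N^{3/2})$, while the best lower bound that we know of has exponent $4/3$. By twisting the parabola with powers of the Frobenius automorphism, we improve on it.

\begin{introthm}
For every $r\geq 3$ there is $c>0$ such that, for all large $N$,
\[ \Ex_r(N,6)\geq N^{23/17}e^{-c\sqrt{\log N}} . \]
\end{introthm}

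We do not claim that $23/17$ is optimal, and the exponent for girth six remains undetermined.

Section \ref{sec1} contains the definitions and the upper bound. In Section \ref{sec2}, we attach a hypergraph to a subset of an abelian group and express its short cycles as linear equations. In Section \ref{sec3}, we construct the subsets which give girth five. Section \ref{sec4} treats sets of integers and girth six.

\section{Generalities on hypergraphs of large girth}
\label{sec1}

An $r$-uniform hypergraph consists of a finite set of vertices and a set of $r$-element subsets of it, called edges. Throughout, $r\geq 3$.

\begin{defn}
A Berge cycle of length $n\geq 2$ consists of distinct vertices $v_1,\dots,v_n$ and distinct edges $e_1,\dots,e_n$ such that $v_j,v_{j+1}\in e_j$ for all $j$, with indices taken modulo $n$. A hypergraph has girth at least $g$ if it has no Berge cycle of length less than $g$.
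\end{defn}

Equivalently, the bipartite incidence graph between vertices and edges has no cycle of length less than $2g$. Adding isolated vertices does not create cycles, so $\Ex_r(N,g)$ is non-decreasing in $N$. The following bound is well known.

\begin{prop}
\label{propupper}
We have $\Ex_r(N,5)\leq \frac{N^{3/2}}{r(r-1)}+\frac Nr$.
\end{prop}

\begin{proof}
Consider a hypergraph of girth at least five with $N$ vertices and $m$ edges, and let $\delta=rm/N$ be its average degree. We may assume that $\delta\geq 1$. Two distinct edges $e,e'$ through a vertex $v$ have no other common vertex. So, together with $u\in e\setminus\set v$ and $u'\in e'\setminus\set v$, they form a path of length $4$ from $u$ to $u'$ in the incidence graph. That graph has no cycle of length at most $8$, hence the path is determined by its ends. By convexity,
\[ N\frac{\delta(\delta-1)}2(r-1)^2\leq \sum_v\binom{\deg v}2(r-1)^2\leq \frac{N^2}2 . \]
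Therefore $\delta\leq 1+\sqrt N/(r-1)$.
\end{proof}

\section{Symmetric hypergraphs}
\label{sec2}

In this section, we consider $r$-partite hypergraphs on which an abelian group acts, regularly on each part. Their girth is controlled by the solutions of finitely many linear equations.

Let $p$ be a prime, let $G$ be a finite vector space over $\F_p$ and let $S\subseteq G$. Let $\lambda=(\lambda_1,\dots,\lambda_r)$ be integers which are distinct modulo $p$. We call them the multipliers. We denote by $\cH(G,S,\lambda)$ the hypergraph with vertex set $\set{1,\dots,r}\times G$ and edges
\[ e(x,s)=\set{(i,x+\lambda_is) : 1\leq i\leq r},\qquad x\in G,\ s\in S . \]
An edge determines $(\lambda_2-\lambda_1)s$, and thus it determines $s$ and $x$. So there are $r|G|$ vertices and $|G||S|$ edges. The elements of $S$ index the orbits of $G$ on the edges.

\begin{ex}
\label{exloue}
Let $G=\F_7$, $S=\set{1,2,4}$ and $\lambda=(0,1,3)$. Written as ordered triples, the edges are the $(x,x+s,x+3s)$, and they form the triangle presentation of order $2$ described in \cite{Loue}. The edges $(0,1,3)$, $(6,1,5)$ and $(0,4,5)$ form a Berge cycle of length $3$. Its vertices make up the triple $(0,1,5)$, which belongs to the presentation obtained by reversing the orbit of the multiplier. Thus the reversals of \cite{Loue} are made along short Berge cycles.
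\end{ex}

\begin{defn}
Let $k\geq 1$ and $\ell\geq 2$. We say that $c=(c_1,\dots,c_n)$ is $(k,\ell)$-admissible if $2\leq n\leq \ell$, the $c_j$ are integers with $0<|c_j|\leq k$, and $c_1+\dots+c_n=0$. A solution of
\[ c_1s_1+\dots+c_ns_n=0 \]
in an abelian group is trivial if, for every element $s$ of the group, the integer $\sum_{j:s_j=s}c_j$ is zero. A subset $S$ is $(k,\ell)$-free if, for every $(k,\ell)$-admissible $c$, all solutions with $s_1,\dots,s_n\in S$ are trivial.
\end{defn}

The $k$-fold Sidon sets are the $(k,4)$-free sets.

\begin{prop}
\label{propgirth}
Let $\ell\in\set{4,5}$, let $k=2^r$, let $p>k$ and let $\lambda_i=2^i$. If $S\subseteq G$ is $(k,\ell)$-free, then $\cH(G,S,\lambda)$ has girth at least $\ell+1$.
\end{prop}

\begin{proof}
Suppose that there is a Berge cycle of length $n\leq \ell$, with vertices $v_j=(i_j,y_j)$ and edges $e(x_j,s_j)$. An edge has one vertex in each part, so $i_j\neq i_{j+1}$. A vertex lies in only one edge of each orbit, so $s_j\neq s_{j+1}$. Let $c_j=\lambda_{i_{j+1}}-\lambda_{i_j}$. Then $c$ is $(k,\ell)$-admissible and $y_{j+1}-y_j=c_js_j$. Summing over $j$ gives $\sum_j c_js_j=0$, and this solution must be trivial.

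In a trivial solution, every value which occurs does so at least twice. On the other hand, cyclically consecutive values are distinct, so a value occurs at most $\lfloor n/2\rfloor$ times. This excludes $n=2$ and $n=3$. It also excludes $n=5$, because every value would occur exactly twice. If $n=4$, then $s_1=s_3\neq s_2=s_4$ and $c_1+c_3=0$, that is,
\[ 2^{i_2}+2^{i_4}=2^{i_1}+2^{i_3} . \]
By uniqueness of binary expansions, $i_2\in\set{i_1,i_3}$. This is a contradiction.
\end{proof}

Free sets can also be moved from vector spaces to the integers.

\begin{prop}
\label{propint}
Let $S\subseteq \F_p^m$ be $(k,\ell)$-free and let $b=k\ell p$. If $N\geq k\ell b^m$, then $\set{1,\dots,N}$ and $\Z/N\Z$ contain $(k,\ell)$-free sets of size $|S|$.
\end{prop}

\begin{proof}
Represent the coordinates of $s\in S$ by integers $s^{(0)},\dots,s^{(m-1)}$ in $\set{0,\dots,p-1}$, and let $\iota(s)=1+\sum_i s^{(i)}b^i$. This defines an injective map to $\set{1,\dots,b^m}$. Suppose that $c$ is admissible and that $\sum_jc_j\iota(s_j)=0$. The integers $\sum_jc_js_j^{(i)}$ have absolute value less than $b$, so they vanish one after the other. Hence $\sum_jc_js_j=0$ in $\F_p^m$, and the solution is trivial. Finally, $|\sum_jc_j\iota(s_j)|<k\ell b^m\leq N$ for all $s_j\in S$, so a solution modulo $N$ is a solution in $\Z$.
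\end{proof}

\section{Construction of dense hypergraphs of girth five}
\label{sec3}

In this section, we find free sets which fill a proportion $p^{-o(1)}$ of a moment curve. The parabola is enough for girth five, but the twisted cubic is needed in Section \ref{sec4}, so we treat all degrees together.

Fix $k\geq 1$ and $\ell\geq 4$, and let $p>k\ell$ be a prime. For $B\subseteq\F_p$, let
\[ S_\ell(B)=\set{(\mu,\mu^2,\dots,\mu^{\ell-2}) : \mu\in B}\subseteq \F_p^{\ell-2} . \]
For a $(k,\ell)$-admissible $c=(c_1,\dots,c_n)$, the solutions of the corresponding equation in $S_\ell(B)$ are given by the $\mu_1,\dots,\mu_n\in B$ such that
\begin{equation}
\label{eqmoment}
\sum_{j=1}^nc_j\mu_j^i=0\qquad\text{for } i=0,1,\dots,\ell-2 .
\end{equation}
Equivalently, $\sum_jc_jf(\mu_j)=0$ for every polynomial $f$ of degree at most $\ell-2$. In particular, the system is invariant under affine changes of the variable $\mu$.

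\begin{prop}
\label{propdistinct}
If a solution of \eqref{eqmoment} in $\F_p$ is not trivial, then $n=\ell$ and the $\mu_j$ are pairwise distinct.
\end{prop}

\begin{proof}
Suppose that the $\mu_j$ take at most $\ell-1$ values, and let $\mu$ be one of them. There is a polynomial of degree at most $\ell-2$ which is equal to $1$ at $\mu$ and vanishes at the other values. So $\sum_{j:\mu_j=\mu}c_j$ is divisible by $p$. Its absolute value is at most $k\ell<p$, hence it is zero.
\end{proof}

For a solution of \eqref{eqmoment} with $\ell$ distinct entries, in any field, we call
\[ \frac{\mu_3-\mu_1}{\mu_2-\mu_1} \]
its shape. The shape is never $0$ or $1$.

\begin{ex}
\label{exshapes}
Let $\ell=4$. Setting $\mu_1=0$, $\mu_2=1$ and eliminating $\mu_4$, we obtain a polynomial equation for the shape. Four instances are listed in Table \ref{tableshapes}. The first has a rational root, and such a shape can be avoided by a Behrend set of integers, as in \cite{Ruzsa}. For the others, one may try to choose $p$ so that the polynomial has no root in $\F_p$. This cannot be done for all of them at once. Indeed, the three discriminants are $48$, $-3$ and $-144$, and their product is a square, so one of them is a square modulo $p$. However, if $p=11 \bmod 12$, then the only one which is a square modulo $p$ is $48$, and the corresponding shapes $(3\pm\sqrt3)/4$ are real.
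\end{ex}

The last observation of this example holds in general, and real shapes turn out to be no harder to avoid than rational ones. The three lemmas below make this precise, and together they prove the following statement.

\begin{theo}
\label{theomain}
Let $k\geq 1$ and $\ell\geq 4$. There is $c_0>0$ such that, for every large enough $x$, there exist a prime $p\in[x/2,x]$ and a set $B\subseteq\F_p$ for which $S_\ell(B)$ is $(k,\ell)$-free and
\[ |B|\geq pe^{-c_0\sqrt{\log p}} . \]
Consequently, for every $r\geq 3$ there is $c>0$ such that $\Ex_r(N,5)\geq N^{3/2}e^{-c\sqrt{\log N}}$ for all large $N$.
\end{theo}

\begin{lemme}
\label{lemmashapes}
There is a polynomial $P\in\Z[X]$, depending only on $k$ and $\ell$, with no repeated complex root and with $P(0)P(1)\neq0$, which has the following property. For every large enough prime $p$ and every $(k,\ell)$-admissible $c$, the shape of every non-trivial solution of \eqref{eqmoment} in $\F_p$ is a root of $P$ modulo $p$.
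\end{lemme}

\begin{proof}
By Proposition \ref{propdistinct}, we only need to consider tuples $c$ of length $\ell$ and solutions with distinct entries. After an affine change of variable, $\mu_1=0$ and $\mu_2=1$, and the shape is $\mu_3$. The system becomes
\[ F_i=c_2+\sum_{j=3}^{\ell}c_j\mu_j^i=0\qquad\text{for } i=1,\dots,\ell-2 , \]
in the $\ell-2$ unknowns $\mu_3,\dots,\mu_\ell$. Let $\Delta=\prod_{1\leq j<j'\leq\ell}(\mu_{j'}-\mu_j)$, and let $Z_c$ be the set of complex solutions with $\Delta\neq0$. The Jacobian determinant of the system is
\[ (\ell-2)!\prod_{j=3}^\ell c_j\prod_{3\leq j<j'\leq \ell}(\mu_{j'}-\mu_j) , \]
and it does not vanish on $Z_c$. So the points of $Z_c$ are isolated points of an algebraic set, and there are finitely many of them.

Let $Z\subseteq\C$ be the set of values taken by $\mu_3$ on all the $Z_c$. It is finite, it is invariant under the automorphisms of $\C$, and it contains neither $0$ nor $1$. Hence $\prod_{\alpha\in Z}(X-\alpha)$ has rational coefficients. Let $P\in\Z[X]$ be a non-zero multiple of it by an integer.

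For each $c$, the polynomial $P(\mu_3)\Delta$ vanishes at every common complex zero of the $F_i$. By the Nullstellensatz, one of its powers lies in the ideal of $\Q[\mu_3,\dots,\mu_\ell]$ generated by the $F_i$. This identity can be reduced modulo any prime which divides none of its denominators. For such a prime, a solution with $\Delta\neq0$ satisfies $P(\mu_3)=0$. Since there are finitely many $c$, the lemma follows.
\end{proof}

Let $a$ be the leading coefficient of $P$, and let $\beta_1,\dots,\beta_t\in\C$ be the numbers $a\alpha$, where $\alpha$ runs over the roots of $P$. They are distinct algebraic integers, all different from $0$ and $a$. Let $L=\Q(\beta_1,\dots,\beta_t)$, which is a Galois extension of $\Q$. Let $K=L\cap\R$, and let $\cO$ be the ring of integers of $K$. We denote by $\mathcal B\subseteq\cO$ the set of those $\beta_i$ which are real.

We use the Chebotarev density theorem in the following form \cite{LO}. For every $\tau\in\mathrm{Gal}(L/\Q)$, a set of primes $p$ of positive natural density admits a prime ideal $\mathfrak P$ of $\cO_L$ above $p$ such that $\tau(\xi)=\xi^p \bmod\mathfrak P$ for all $\xi\in\cO_L$. By the prime number theorem, such a set of primes meets $[x/2,x]$ for every large $x$.

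\begin{lemme}
\label{lemmaprimes}
For every large enough $x$, there exist a prime $p\in[x/2,x]$ and a ring homomorphism $\varphi:\cO\to\F_p$ such that every root $\nu\in\F_p$ of $P$ satisfies $a\nu=\varphi(\beta)$ for some $\beta\in\mathcal B$.
\end{lemme}

\begin{proof}
Let $\tau$ be the restriction of complex conjugation to $L$, and choose $p\in[x/2,x]$ and $\mathfrak P$ as above. For large $x$, the prime $p$ divides neither $a$ nor the non-zero integer $\prod_{i<j}(\beta_i-\beta_j)^2$. So the $\beta_i$ are distinct modulo $\mathfrak P$. Every $\xi\in\cO$ is fixed by $\tau$, and thus $\xi^p=\xi\bmod\mathfrak P$. Hence reduction modulo $\mathfrak P$ defines a homomorphism $\varphi:\cO\to\F_p$.

Let $\nu\in\F_p$ be a root of $P$. From the identity $aP(X)a^{t-2}=\prod_i(aX-\beta_i)$, we get $a\nu=\beta_i\bmod\mathfrak P$ for some $i$. The residue of $\beta_i$ then lies in $\F_p$, so
\[ \tau(\beta_i)=\beta_i^p=\beta_i\bmod\mathfrak P . \]
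But $\tau(\beta_i)$ is one of $\beta_1,\dots,\beta_t$, and these are distinct modulo $\mathfrak P$. Therefore $\tau(\beta_i)=\beta_i$, which means that $\beta_i\in\mathcal B$.
\end{proof}

The next lemma is the argument of Behrend \cite{Behrend}, with digits in $\cO$ instead of $\Z$. The field $K$ need not be totally real. We prescribe the squared radius of the sphere exactly, as an element of $\cO$, and then a single real embedding is enough.

\begin{lemme}
\label{lemmasphere}
There is $c_0>0$ such that, for every large enough prime $p$ and every ring homomorphism $\varphi:\cO\to\F_p$, there is a set $B\subseteq\F_p$ of size at least $pe^{-c_0\sqrt{\log p}}$ which contains no solution of
\begin{equation}
\label{eqshape}
a(\mu_3-\mu_1)=\varphi(\beta)(\mu_2-\mu_1)
\end{equation}
with $\beta\in\mathcal B$ and $\mu_1\neq\mu_2$.
\end{lemme}

\begin{proof}
Let $D=[K:\Q]$. Fix a $\Z$-basis of $\cO$, and let $\|\xi\|$ be the largest absolute value of a coordinate of $\xi$. Choose integers $A,C\geq2$ such that, for all $\xi,\eta\in\cO$ and $\beta\in\mathcal B$,
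\[ \|\xi\eta\|\leq C\|\xi\|\|\eta\|,\qquad |N_{K/\Q}(\xi)|\leq C\|\xi\|^D,\qquad \|a\xi-\beta\eta\|\leq A\max(\|\xi\|,\|\eta\|) . \]
These constants do not depend on $p$. Let $M=(p/C)^{1/D}$. The kernel of $\varphi$ has index $p$ in $\cO$, so a non-zero element $\xi$ of it has norm divisible by $p$, and thus $\|\xi\|\geq M$. Set
\[ d=\lfloor\sqrt{\log M}\rfloor,\qquad h=\lfloor M^{1/d}/A\rfloor,\qquad H=Ah . \]
For large $p$, we have $H^d\leq M$ and $M^{1/d}/(2A)\leq h\leq e^{2\sqrt{\log M}}$. Consider the $\cO$-linear map
\[ \psi:(\gamma_0,\dots,\gamma_{d-1})\in\cO^d\longmapsto\varphi\Big(\sum_{i=0}^{d-1}\gamma_iH^i\Big)\in\F_p , \]
where $\cO$ acts on $\F_p$ through $\varphi$. We claim that
\begin{equation}
\label{eqlift}
\text{if $\psi(\gamma)=0$ and $\|\gamma_i\|<H$ for all $i$, then $\gamma=0$.}
\end{equation}
Indeed, $\|\sum_i\gamma_iH^i\|\leq H^d-1<M$, so $\sum_i\gamma_iH^i=0$ in $\cO$. The coordinates of $\gamma_0$ are then divisible by $H$, hence they vanish. The same follows in turn for $\gamma_1,\dots,\gamma_{d-1}$.

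Let $\Omega\subseteq\cO$ be the set of the $h^D$ elements whose coordinates lie in $\set{0,\dots,h-1}$. By \eqref{eqlift}, the map $\psi$ is injective on $\Omega^d$. For $\xi\in\Omega^d$, the element $Q(\xi)=\sum_i\xi_i^2$ of $\cO$ satisfies $\|Q(\xi)\|\leq Cdh^2$. So $Q$ takes at most $(3Cdh^2)^D$ values on $\Omega^d$. Let $\Sigma\subseteq\Omega^d$ be a largest set on which $Q$ is constant, and let $B=\psi(\Sigma)$. Then
\[ |B|\geq\frac{h^{dD}}{(3Cdh^2)^D}\geq\frac pC\,(2A)^{-dD}\big(3Cd\,e^{4\sqrt{\log M}}\big)^{-D}\geq pe^{-c_0\sqrt{\log p}} , \]
for a constant $c_0$ which does not depend on $p$ or $\varphi$.

Suppose that \eqref{eqshape} holds with $\mu_1=\psi(\xi)$, $\mu_2=\psi(\eta)$ and $\mu_3=\psi(\zeta)$, where $\xi,\eta,\zeta\in\Sigma$ and $\xi\neq\eta$. Let $\gamma=a(\zeta-\xi)-\beta(\eta-\xi)\in\cO^d$. We have $\psi(\gamma)=0$ and $\|\gamma_i\|\leq A(h-1)<H$, so $\gamma=0$ by \eqref{eqlift}. Since $K\subseteq\R$, we can read this as an equality in $\R^d$, namely
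\[ \zeta=\xi+\frac\beta a(\eta-\xi) . \]
As $\beta/a\notin\set{0,1}$, the points $\xi,\eta,\zeta$ are distinct and collinear. But they have the same Euclidean norm, and a line meets a sphere in at most two points. This contradiction ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}]
Let $p$ and $\varphi$ be given by Lemma \ref{lemmaprimes}, and let $B$ be given by Lemma \ref{lemmasphere}. Suppose that \eqref{eqmoment} has a non-trivial solution in $B$. Its entries are distinct by Proposition \ref{propdistinct}, and its shape $\nu$ is a root of $P$ by Lemma \ref{lemmashapes}. So $a\nu=\varphi(\beta)$ for some $\beta\in\mathcal B$. This gives a solution of \eqref{eqshape} in $B$ with $\mu_1\neq\mu_2$, which is impossible. Hence $S_\ell(B)$ is $(k,\ell)$-free.

For the second statement, take $k=2^r$, $\ell=4$ and $x=(N/r)^{1/2}$. By Proposition \ref{propgirth}, the hypergraph $\cH(\F_p^2,S_4(B),\lambda)$ with $\lambda_i=2^i$ has girth at least five. It has $rp^2\leq N$ vertices, and its number of edges is
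\[ p^2|B|\geq\Big(\frac N{4r}\Big)^{3/2}e^{-c_0\sqrt{\log N}} . \qedhere \]
\end{proof}

\section{More examples and other girths}
\label{sec4}

We begin with sets of integers. The case $\ell=4$ of the following proposition, together with Proposition \ref{propupper} and Theorem \ref{theomain}, completes the proof of the first theorem of the introduction.

\begin{prop}
\label{propsidon}
Let $k\geq1$ and $\ell\geq4$. There is $c>0$ such that, for all large $N$, both $\set{1,\dots,N}$ and $\Z/N\Z$ contain a $(k,\ell)$-free set of size at least $N^{1/(\ell-2)}e^{-c\sqrt{\log N}}$.
\end{prop}

\begin{proof}
Apply Theorem \ref{theomain} with $x=(k\ell)^{-1}(N/k\ell)^{1/(\ell-2)}$, and then Proposition \ref{propint} with $m=\ell-2$.
\end{proof}

For $\ell=4$ the exponent is optimal, because the non-zero differences of a $(k,4)$-free set of integers are pairwise distinct. For $\ell=5$ we obtain the exponent $1/3$, which through Proposition \ref{propgirth} only recovers the exponent $4/3$ for girth six. We now improve it to $6/17$.

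Let $V=\F_{p^6}$, and let $\Tr:V\to\F_p$ be the trace. Fix an $\F_p$-linear isomorphism $u\mapsto(u',u'')$ from $V$ to $\F_{p^3}\times\F_{p^3}$, and let
\[ R(u)=\big(N_{\F_{p^3}/\F_p}(u'),N_{\F_{p^3}/\F_p}(u'')\big)\in\F_p^2 . \]
The two components of $R$ are cubic forms over $\F_p$, and $R(u)=0$ only if $u=0$. Note also that $u^{1+p^3}\in\F_{p^3}$ for all $u\in V$. We may therefore define
\[ G=V\times\F_{p^3}\times V\times\F_p^2,\qquad \theta:u\in V\mapsto\big(u,\,u^{1+p^3},\,u^{1+p^2},\,R(u)\big)\in G . \]
The group $G$ has order $p^{17}$, and $\theta$ is injective.

The next proposition shows that the solutions in $\theta(V)$ lie on affine lines over $\F_p$, where they reduce to the system \eqref{eqmoment}. Its ingredients come from coding theory. The rank argument is that of Delsarte and Gabidulin \cite{Delsarte,Gabidulin}, and the use of norm forms follows Dumer and Yekhanin \cite{Dumer,YD}. The ratio $17/6$ is also recorded in \cite{YD} for codes of distance six over $\F_4$, a field which is too small for Proposition \ref{propgirth}.

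\begin{prop}
\label{propline}
Let $p>5k$, let $c=(c_1,\dots,c_n)$ be $(k,5)$-admissible, and let $u_1,\dots,u_n\in V$ satisfy $\sum_jc_j\theta(u_j)=0$. Then there exist $w\in V\setminus\set0$ and $\mu_1,\dots,\mu_n\in\F_p$ such that $u_j=u_n+\mu_jw$ for all $j$, and
\[ \sum_{j=1}^nc_j\mu_j^i=0\qquad\text{for } i=0,1,2,3 . \]
\end{prop}

\begin{proof}
Let $\delta_j=u_j-u_n$, and let $E\subseteq V$ be the $\F_p$-span of the $\delta_j$. We have $\delta_n=0$ and $\sum_jc_j\delta_j=0$, so $\dim E\leq n-2\leq3$. For $0\leq b\leq5$, let
\[ M_b=\sum_jc_j\delta_j^{1+p^b}=\sum_jc_ju_j^{1+p^b} . \]
The two sums agree because $\sum_jc_j=0$ and $\sum_jc_j\delta_j=0$. By assumption $M_2=M_3=0$, and then $M_4=M_2^{p^4}=0$. Consider the $\F_p$-linear map $\Phi:V\to E$ given by
\[ \Phi(y)=\sum_jc_j\Tr(\delta_jy)\delta_j=\sum_{b=0}^5M_by^{p^b}=M_0y+M_1y^p+M_5y^{p^5} . \]
Its kernel has at least $p^3$ elements. However, $\Phi(y)^p=M_5^py+M_0^py^p+M_1^py^{p^2}$ is a polynomial in $y$ of degree at most $p^2$. So all its coefficients vanish, and $\Phi=0$. It follows that, for all $y,z\in V$,
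\[ \sum_jc_j\Tr(\delta_jy)\Tr(\delta_jz)=\Tr(z\Phi(y))=0 . \]

Equip $\F_p^n$ with the non-degenerate bilinear form $\sum_jc_jX_jY_j$, and let
\[ W=\set{(\Tr(\delta_1y),\dots,\Tr(\delta_ny)) : y\in V}\subseteq\F_p^n . \]
Since the trace form is non-degenerate, $\dim W=\dim E$. We have just shown that $W$ is totally isotropic. The vector $\mathbf 1=(1,\dots,1)$ is isotropic because $\sum_jc_j=0$, and it is orthogonal to $W$ because $\sum_jc_j\delta_j=0$. It does not lie in $W$, because $\delta_n=0$. So $W\oplus\F_p\mathbf 1$ is totally isotropic, and $\dim E+1\leq n/2\leq5/2$. Thus $\dim E\leq1$, and we can write $\delta_j=\mu_jw$ with $w\neq0$ and $\mu_j\in\F_p$.

The equation for $i=0$ holds by admissibility. Those for $i=1$ and $i=2$ follow from $\sum_jc_j\delta_j=0$ and $M_3=0$. Finally, $R(u_n+\mu w)$ is a polynomial of degree $3$ in $\mu\in\F_p$, with leading coefficient $R(w)\neq0$. Using the equations for $i\leq2$, we get
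\[ 0=\sum_jc_jR(u_j)=\Big(\sum_jc_j\mu_j^3\Big)R(w) , \]
which is the equation for $i=3$.
\end{proof}

\begin{theo}
\label{theosix}
For every $r\geq3$ there is $c>0$ such that $\Ex_r(N,6)\geq N^{23/17}e^{-c\sqrt{\log N}}$ for all large $N$.
\end{theo}

\begin{proof}
Let $p$ and $B$ be given by Theorem \ref{theomain} with $k=2^r$, $\ell=5$ and $x=(N/r)^{1/17}$. Fix a basis of $V$ over $\F_p$, and let $U\subseteq V$ be the set of vectors whose six coordinates lie in $B$. We show that $S=\theta(U)$ is $(k,5)$-free.

Suppose that $\sum_jc_j\theta(u_j)=0$ with $u_j\in U$, and write $u_j=u_n+\mu_jw$ as in Proposition \ref{propline}. Choose a coordinate function $\pi:V\to\F_p$ such that $\pi(w)\neq0$. The elements
\[ \pi(u_j)=\pi(u_n)+\mu_j\pi(w) \]
lie in $B$, and by affine invariance they satisfy \eqref{eqmoment} with $\ell=5$. Since $S_5(B)$ is $(k,5)$-free, they form a trivial solution. Moreover, $\pi(u_j)=\pi(u_{j'})$ if and only if $u_j=u_{j'}$. So the original solution is trivial as well.

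By Proposition \ref{propgirth}, the hypergraph $\cH(G,S,\lambda)$ with $\lambda_i=2^i$ has girth at least six. It has $rp^{17}\leq N$ vertices and
\[ p^{17}|B|^6\geq p^{23}e^{-6c_0\sqrt{\log p}} \]
edges. Since $p\geq\frac12(N/r)^{1/17}$, the theorem follows.
\end{proof}

\begin{rmq}
The proof that $\theta(U)$ is $(k,5)$-free works for every $k$. By Proposition \ref{propint}, the interval $\set{1,\dots,N}$ therefore contains $(k,5)$-free sets of size $N^{6/17-o(1)}$.
\end{rmq}

\section{Tables}

\begin{table}[h!]
\caption{The shapes of four equations, from Example \ref{exshapes}.}
\label{tableshapes}
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$(c_1,c_2,c_3,c_4)$ & Polynomial & Complex roots \\
\hline
$(1,-1,2,-2)$ & $4X-3$ & $3/4$ \\
$(1,3,-2,-2)$ & $8X^2-12X+3$ & $(3\pm\sqrt3)/4$ \\
$(1,1,1,-3)$ & $X^2-X+1$ & $(1\pm\sqrt{-3})/2$ \\
$(1,2,3,-6)$ & $9X^2-12X+8$ & $(2\pm2\sqrt{-1})/3$ \\
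\hline
\end{tabular}
\end{center}
\end{table}

\begin{table}[h!]
\caption{Exponents of $N$ in the bounds for $\Ex_r(N,g)$, up to $o(1)$.}
\label{tableexponents}
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$g$ & $r$ & Earlier lower bound & This paper & Upper bound \\
\hline
$5$ & $3\leq r\leq 6$ & $3/2$ & $3/2$ & $3/2$ \\
$5$ & $r\geq 7$ & $10/7$ & $3/2$ & $3/2$ \\
$6$ & $r\geq 3$ & $4/3$ & $23/17$ & $3/2$ \\
\hline
\end{tabular}
\end{center}
\end{table}

\end{document}
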